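\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}

\renewcommand{\thepart}{\Roman{part}}
\numberwithin{equation}{subsection}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Hom}{Hom}
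\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cor}{cor}

\title[Invariants of odd order for $E_8$]{Cohomological invariants of odd order for groups of type $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11E72; Secondary: 20G41, 16K50, 14E08}

\begin{document}

\begin{abstract}
We classify the mod $3$ cohomological invariants of the split group of type $E_8$ in all degrees: every normalised invariant is a multiple of the Rost invariant. At the prime $3$, torsors under this group are governed by pairs of central simple algebras of degree $3$ whose Brauer classes span a group of classes of index at most $3$. We give a normal form for these pairs and determine their invariants. Together with Garibaldi's result at the prime $5$, this gives all invariants of odd order of $E_8$. It also shows that the unramified cohomology of the classifying space of $E_8$ has no nonconstant odd torsion, in any degree.
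\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Torsors under $E_8$ are hard to write down, and much of what we know about them comes from a single cohomological invariant. This is the Rost invariant, which has degree $3$ and order $60$, and which generates all normalised invariants of that degree \cite[Part~2]{GMS}. Serre's problem of determining \emph{all} the invariants of a group \cite[Part~1]{GMS} splits, for $E_8$, into three problems, at the primes $2$, $3$ and $5$. In this paper we solve the problem at $3$.

Some context will explain why this case stands out. The mod $3$ invariants of $F_4$ and of the split simply connected groups $E_6$ and $E_7$, and the mod $5$ invariants of $E_8$, are all determined in Garibaldi's memoir \cite{Gar09}. In each of these cases, every torsor comes from a small finite abelian subgroup after an extension of degree prime to the prime in question. This leaves one pair consisting of a simply connected exceptional group and an odd prime, namely $(E_8,3)$, and there the method breaks down. The group $E_8$ does contain a remarkable subgroup $(\ZZ/3\ZZ)^5$. Reichstein and Youssin used it to show that the essential $3$-dimension is at least $5$ \cite{RY}, and this raised the question whether $E_8$ has a mod $3$ invariant of degree $5$. But most torsors do not come from this subgroup.

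The kernel of the Rost invariant at $3$ was studied by Chernousov \cite{Che}. Invariants of higher degree have been constructed at the prime $2$ on special classes of torsors; see \cite{Sem} and the recent paper \cite{GHZ}. To our knowledge, the mod $3$ invariants of $E_8$ had not been determined in any degree above $3$.

Let $k$ be a field of characteristic not $2$ or $3$, let $E_8$ denote the split group of that type over $k$, and let $r\colon H^1(*,E_8)\to H^3(*,\mu_3^{\otimes 2})$ be the $3$-primary part of the Rost invariant. The following is proved in Theorem~\ref{thm:E8} and in \ref{sec:general-k}.

\begin{theoremalpha}\label{thm:A}
For all integers $d\ge 0$ and $j$, every normalised invariant
\[
H^1(*,E_8)\to H^d(*,\mu_3^{\otimes j})
\]
is equal to $\lambda\cdot r$ for a unique $\lambda\in H^{d-3}(k,\mu_3^{\otimes(j-2)})$.
\end{theoremalpha}

In particular, over an algebraically closed field the only nonzero normalised mod $3$ invariants are $\pm r$, and there is none of degree $5$.

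Invariants also control the classical obstructions to the rationality of the field $k(V)^{E_8}$, where $V$ is a generically free representation. The unramified cohomology of this field is known to be trivial in degree $2$ \cite{Bog} and in degree $3$ \cite{Gar06}; see also \cite{Baek}. Away from the prime $2$ we can treat every degree (see \ref{sec:odd} and \ref{sec:unramified}).

\begin{theoremalpha}\label{thm:B}
Let $k$ have characteristic $0$, and let $d\geq 0$.
\begin{enumerate}[\rm (1)]
\item The normalised invariants $H^1(*,E_8)\to H^d(*,\QQ/\ZZ(d-1))$ of odd order form a group isomorphic to $K^M_{d-3}(k)/15$. The isomorphism is multiplication by the odd part of the Rost invariant.
\item Every class of odd order in $H^d_{\rm nr}(k(V)^{E_8}/k,\QQ/\ZZ(d-1))$ comes from $k$.
\end{enumerate}
\end{theoremalpha}

Our strategy is borrowed from Rigby's classification of the invariants of $\mathbf{Spin}_{14}$ \cite{Rig}. There, a general vector in a tensor product reduces the structure group to a subgroup assembled from small groups. The invariants are then peeled off one at a time, by the residue maps of a fibration with central fibre. In our setting the tensor product is that of the Albert algebra with a $3$-dimensional space, and the subgroup is a central product $\bS$ of four copies of $\mathbf{SL}_3$. The base of the fibration is the following functor. We call a pair $(A,B)$ of Brauer classes of exponent dividing $3$ \emph{tight} if $A$, $B$, $A+B$ and $A-B$ all have index at most $3$. (The word is used for quaternion algebras in \cite{CDL}.) The next statement combines Theorem~\ref{thm:surj} with \ref{sec:fibration}.

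\begin{theoremalpha}\label{thm:C}
Every $E_8$-torsor comes from $\bS$ after an extension of degree prime to $3$. The $\bS$-torsors, taken up to twisting by the centre of $\bS$, correspond bijectively to tight pairs.
\end{theoremalpha}

This is an analogue of Petrov's description of $E_7$ at the prime $2$ by seven quaternion algebras \cite{Pet}, which rests on work of Qu\'eguiner-Mathieu and Tignol \cite{QT}. Its proof uses only a classical generic stabiliser. It may overlap with recent work on essential $p$-dimension \cite{ED}, and we claim no novelty for it.

The real difficulty is to find the invariants of tight pairs. Two symbols with a common slot form a tight pair, but not every tight pair is of this kind, as Jacob and Wadsworth showed \cite{JW}. We prove in Theorem~\ref{thm:pairs} that invariants cannot see the difference.

\begin{theoremalpha}\label{thm:D}
Suppose that $k$ is perfect and contains a primitive cube root of unity. A mod $3$ invariant of tight pairs is zero if it vanishes on the pairs with a common slot. The invariants $1$, $A$ and $B$ form a basis for the module of all mod $3$ invariants of tight pairs.
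\end{theoremalpha}

The proof moves an arbitrary tight pair along a chain of lines until it acquires a common slot. As in Rost's chain lemma \cite{Rost}, we use the fact that the Kummer elements of an algebra of degree $3$ form a quadric. The lines are found by solving systems of linear and quadratic equations, which costs nothing at the prime $3$.

Part~I contains the facts we need about algebras of degree $3$ and about the subgroup $\bS$. Part~II contains the classification. We prove nothing about the prime $2$, and we do not settle the rationality of $k(V)^{E_8}$.

\part{The algebras and the algebraic groups}

\section{Preliminaries}

Until \ref{sec:general-k}, we assume that $k$ is perfect, of characteristic not $2$ or $3$, and that it contains a primitive cube root of unity $\omega$. All fields are extensions of $k$. We use $\omega$ to identify $\mu_3$ with $\ZZ/3\ZZ$.

\subsection{Cohomological invariants}\label{sec:inv}
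We write $H(F)=\bigoplus_{d\geq 0}H^d(F,\ZZ/3\ZZ)$, and $(a)$ for the class of $a\in F^\times$ in degree $1$. This ring is graded-commutative, so $(a)\cdot(a)=0$. An \emph{invariant} of a functor $\mathcal F$ from fields to sets is a natural transformation $\mathcal F\to H$. The invariants form an $H(k)$-module $\Inv(\mathcal F)$. An invariant of an algebraic group $G$ is an invariant of $H^1(*,G)$, and it is \emph{normalised} if it vanishes on the trivial torsor.

Over any field $L$, an invariant of $\mu_3^n$ can be written uniquely as
\begin{equation}\label{eq:expand}
(c_1,\dots,c_n)\longmapsto\sum_{i_1<\dots<i_m}(c_{i_1})\cdots(c_{i_m})\cdot\lambda_{i_1\dots i_m}
\end{equation}
with coefficients in $H(L)$; see \cite[\S2 and Lemma~6.7]{Gar09}.

\subsection{$3$-closed fields}\label{sec:closed}
A field is \emph{$3$-closed} if it is perfect and the degree of each of its finite extensions is a power of $3$. Such a field is infinite, and each of its cubic extensions is obtained by adjoining a cube root. Every field $F$ has a $3$-closed extension $F'$ which is a union of finite extensions of degree prime to $3$. The map $H(F)\to H(F')$ is injective, so an invariant that vanishes over all $3$-closed fields is zero.

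We shall often use the following consequence of B\'ezout's theorem \cite[Ch.~4]{Pfi}.
\begin{enumerate}
\item[(Q)] \emph{Over a $3$-closed field, any system of at most $n$ homogeneous equations of degree $1$ or $2$ has a solution in $\PP^n$.}
\end{enumerate}

\subsection{Symbols, slots and Kummer elements}\label{sec:symbols}
We identify $H^2(F,\ZZ/3\ZZ)$ with the $3$-torsion of the Brauer group. By a \emph{symbol} we always mean a class $(a,b)=(a)\cdot(b)$ of degree $2$. By Wedderburn's theorem \cite[\S19]{KMRT}, the symbols are exactly the classes of central simple algebras of degree $3$.

We call $u\in F^\times$ a \emph{slot} of a class $C$ if $C=(u,x)$ for some $x$, or equivalently if $F(\sqrt[3]{u})$ splits $C$. This depends only on the subgroup of $F^\times/F^{\times3}$ generated by $u$. The classes having $u$ as a slot form a subgroup, and every element of $F^\times$ is a slot of $0$.

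An element $X$ of an algebra $D$ of degree $3$ is a \emph{Kummer element} if
\[
\Trd(X)=\Trd(X^2)=0.
\]
In that case $X^3=\Nrd(X)$. If $D$ is a division algebra, its slots are the cubes of its nonzero Kummer elements. Finally, a theorem of Merkurjev and Suslin \cite[Theorem~12.2]{MS} says that, for $D$ of degree $3$ and $w\in F^\times$,
\begin{equation}\label{eq:MS}
(w)\cdot[D]=0\quad\text{if and only if}\quad w\in\Nrd(D^\times).
\end{equation}

\subsection{Residues}\label{sec:residues}
For a Laurent series field there is an exact sequence
\[
0\to H(\kappa)\to H(\kappa((\pi)))\xrightarrow{\ \partial\ }H(\kappa)\to0
\]
\cite[Part~1, \S7]{GMS}. A symbol over $\kappa((\pi))$ can always be written as $(f,g)$ with $f\in\kappa^\times$, and its residue is then a multiple of $(f)$. So a symbol with residue $0$ is a symbol over $\kappa$, and a symbol with residue $(a)\neq0$ has $a$ as a slot.

If $F$ is perfect, the completion of $F(y)$ at a closed point $P$ of the affine line is a Laurent series field over $F(P)$. A class in $H(F(y))$ whose residues at all these points vanish comes from $H(F)$ \cite[Part~1, \S9]{GMS}. This gives the following principle.

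\begin{lemma}\label{lem:deform}
Let $\alpha\in\Inv(\mathcal F)$, let $F$ be perfect, and let $\nu\in\mathcal F(F(y))$. Suppose that $\alpha(\nu)$ has residue $0$ at every closed point of the affine line. Suppose also that, for $i=0,1$, the image of $\nu$ over $F((y-i))$ is the scalar extension of some $\nu_i\in\mathcal F(F)$. Then $\alpha(\nu_0)=\alpha(\nu_1)$.
\end{lemma}

\begin{proof}
The class $\alpha(\nu)$ comes from some $h\in H(F)$. The classes $h$ and $\alpha(\nu_i)$ agree over $F((y-i))$, so they are equal.
\end{proof}

\section{Slots of algebras of degree $3$}

The aim of this section is to find slots of different algebras that satisfy a multiplicative relation.

\subsection{Two descents of one algebra}\label{sec:descents}
Let $K=F(\gamma)$ be a cubic field extension with $\gamma^3=w$, and let $\sigma$ be the automorphism with $\sigma(\gamma)=\omega\gamma$. Let $D$ and $D'$ be algebras of degree $3$ over $F$, and suppose that we are given an identification $D_K=D'_K$. Write $\sigma$ also for the semilinear automorphism of $D_K$ that fixes $D$. By the Skolem--Noether theorem, the semilinear automorphism that fixes $D'$ is $\Int(x)\circ\sigma$ for some $x\in D_K^\times$, unique up to a scalar. Since this automorphism has order $3$, the element $x\,\sigma(x)\,\sigma^2(x)$ is central. We call $x$ the \emph{position} of $D'$ relative to $D$.

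\begin{lemma}\label{lem:kummer-position}
Suppose that $F$ is $3$-closed and that the position $x$ is a Kummer element. Then $D$ has a slot $u$ such that $uw$ or $uw^{-1}$ is a slot of $D'$.
\end{lemma}

\begin{proof}
If $D_K$ is split, take $u=w$. So assume that $D_K$ is a division algebra. It is enough to find a nonzero $X\in D$ with $X^3\in F$ and $xXx^{-1}=\omega^{\pm1}X$. Indeed, $X\gamma^{\mp1}$ is then fixed by $\Int(x)\circ\sigma$, so it lies in $D'$, and we can take $u=X^3$.

Put $a=x$, $b=\sigma(x)$ and $c=\sigma^2(x)$, and let $t$ be the scalar $abc$. The elements $a^3$, $b^3$, $c^3$ are the reduced norms of $a$, $b$, $c$, so their product is $t^3$. Hence $(ab)^3=t^3c^{-3}=a^3b^3$, which gives $baba=a^2b^2$. Let $\theta=ab^{-1}$. Then $\sigma(\theta)=bc^{-1}=t^{-1}bab$ and $\sigma^2(\theta)=ca^{-1}=tb^{-1}a^{-2}$. It follows that
\begin{equation}\label{eq:theta}
\theta\,\sigma(\theta)=t^{-1}a^2b=\sigma(\theta)\,\theta,
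\qquad
a^{-1}\theta a=t^{-1}a^3\,\sigma^2(\theta).
\end{equation}

If $\theta\in K$, the line $Kx$ is stable under $\sigma$, so it is spanned by a Kummer element $X_0\in D$. There is an $X\in D^\times$ with $X_0X=\omega XX_0$. Its cube commutes with $X_0$ and $X$, which generate $D$, so $X$ is as required.

Otherwise $E=K(\theta)$ is a maximal subfield of $D_K$. By \eqref{eq:theta}, it is stable under $\sigma$ and under conjugation by $a$. Therefore $E=E_0\otimes K$ for a cubic subfield $E_0\subset D$, and $E_0=F(X)$ with $X^3\in F$. Suppose that $a$ centralises $E$. Then $E=K(a)$, and the Kummer elements of $E$ form the two lines $Ka$ and $Ka^2$. The automorphism $\sigma$ has order $3$, so it preserves each line, which contradicts $\theta\notin K$. Thus $a$ induces a nontrivial $K$-automorphism of $K(X)$, and $aXa^{-1}=\omega^{\pm1}X$.
\end{proof}

There are two ways to arrange that the position is a Kummer element. The first is to choose the field $K$ well. For this we use the classical link between $3\times3\times3$ tensors and plane cubics (see \cite{BH}).

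\begin{proposition}\label{prop:three}
Let $F$ be $3$-closed, and let $C_0,C_1,C_2$ be symbols with $C_2=C_0+C_1$. Then $C_1$ and $C_2$ have slots $u_1$ and $u_2$ such that $u_1/u_2$ is a slot of $C_0$.
\end{proposition}

\begin{proof}
If $C_0=0$, take $u_1=u_2$. So assume $C_0\neq0$. Let $D_i$ be the algebra of degree $3$ in the class $C_i$, and write $D_i=\End(U_i)$ over an algebraic closure. The Galois group acts on each $\PP(U_i)$. Because $C_2-C_0-C_1=0$, the induced $F$-form of $\PP(\Hom(U_0\otimes U_1,U_2))$ is a projective space, and its $F$-points are dense. Choose an $F$-point $v$ such that the cubic curve
\[
\Gamma=\{e\in\PP(U_0)\mid \det v(e)=0\}
\]
is smooth; here we view $v(e)$ as a map $U_1\to U_2$. This is possible because a general determinantal cubic is smooth. The curve $\Gamma$ is Galois-stable.

There are exactly four triangles containing the nine flexes of $\Gamma$. If $e_0,e_1,e_2$ represent the vertices of one of them, then the equation of $\Gamma$ has Hesse form \cite[\S2]{AD}:
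\begin{equation}\label{eq:hesse}
\det v(\lambda_0e_0+\lambda_1e_1+\lambda_2e_2)
=a_0\lambda_0^3+a_1\lambda_1^3+a_2\lambda_2^3+b\lambda_0\lambda_1\lambda_2,
\qquad a_0a_1a_2\neq0.
\end{equation}
The Galois group is a pro-$3$ group, so it fixes one of the four triangles. It fixes no vertex, because $C_0\ne0$. So the vertices are defined over a cubic extension $K=F(\sqrt[3]{w})$, and $w$ is a slot of $C_0$. Number them so that $\sigma$ takes $[e_0]$ to $[e_1]$.

Conjugation by $v(e_0)$ is a $K$-isomorphism $(D_1)_K\to(D_2)_K$, and its transform under $\sigma$ is conjugation by $v(e_1)$. If we use it to identify the two algebras, the position of $D_2$ relative to $D_1$ is a scalar multiple of $v(e_0)^{-1}v(e_1)$. Setting $\lambda_2=0$ in \eqref{eq:hesse} shows that this is a Kummer element. Now apply Lemma~\ref{lem:kummer-position}.
\end{proof}

The second way keeps $K$ and modifies one of the algebras.

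\begin{proposition}\label{prop:move}
Let $F$ be $3$-closed. Let $C\neq 0$ and $B=C+(w,t)$ be symbols. Then there are a slot $s$ of $C$, a slot $u$ of $C+(w,s)$, and a sign $\epsilon=\pm1$ such that $uw^\epsilon$ is a slot of $B$.
\end{proposition}

\begin{proof}
If $w$ is a cube, let $s=u$ be any slot of $C$. Otherwise let $D$ and $D'$ be the algebras of degree $3$ in the classes $C$ and $B$. They become isomorphic over $K=F(\sqrt[3]{w})$; let $x$ be the position of $D'$ relative to $D$. Consider the conditions
\[
\Trd(X)=\Trd(X^2)=0,\qquad \Trd(xX)=\Trd((xX)^2)=0
\]
on $X\in D$. The last two take values in $K$, so altogether these are eight equations of degree at most $2$ on $\PP(D)=\PP^8$. By (Q) there is a solution $X\neq0$, and it is invertible since $D$ is a division algebra.

Choose $Y\in D^\times$ with $XY=\omega YX$. The automorphism $\sigma_1=\Int(X^{-1})\circ\sigma$ of $D_K$ has order $3$, and its fixed algebra $D_1$ is generated by $X$ and $Y\gamma$. So $[D_1]=C+(w,s)$, where $s$ is $X^3$ or its inverse. Since $\Int(x)\circ\sigma=\Int(xX)\circ\sigma_1$, the position of $D'$ relative to $D_1$ is the Kummer element $xX$. Lemma~\ref{lem:kummer-position} completes the proof.
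\end{proof}

\subsection{Tight pairs}\label{sec:tight}
Let $\cU(F)$ be the set of tight pairs over $F$, that is, pairs $(A,B)$ such that $A$, $B$, $A+B$ and $A-B$ are symbols. A pair is \emph{linked} if $A$ and $B$ have a common slot. Linked pairs are tight.

Suppose that $C$ is a class with slots $u_1$ and $u_2$, and let $t\in F^\times$. Define
\begin{equation}\label{eq:Pi}
\Pi(C,u_1,u_2,t)=(A,B),\qquad A=(u_1/u_2,\,t),\quad B=C+(u_1u_2,\,t).
\end{equation}
Then $B+A=C+(u_1^2,t)$ and $B-A=C+(u_2^2,t)$ are symbols. So this pair is tight if and only if $B$ is a symbol.

\begin{lemma}\label{lem:normal}
Let $(A,B)\in\cU(F)$. Suppose that $u_1$, $u_2$ and $u_1/u_2$ are slots of $B+A$, $B-A$ and $A$ respectively. Then $(A,B)=\Pi(C,u_1,u_2,t)$ for some $C$ and $t$. Such slots exist if $F$ is $3$-closed.
\end{lemma}

\begin{proof}
Write $A=(u_1/u_2,t)$ and put $C=B-(u_1u_2,t)$. Then
\[
C=(B+A)-(u_1^2,t)=(B-A)-(u_2^2,t),
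\]
so $u_1$ and $u_2$ are slots of $C$. The last assertion is Proposition~\ref{prop:three}, applied to $B-A=A+(B+A)$.
\end{proof}

\section{Galois cohomology of $E_8$ at the prime $3$}

\subsection{The subgroups $\bM$ and $\bS$}\label{sec:subgroups}
Fix a split maximal torus $T\subset E_8$, with Weyl group $W$. Let $\bM\supset T$ be a subgroup of type $E_6+A_2$. Let $\bS\subset\bM$ be the subgroup of type $4A_2$ obtained from a subsystem $3A_2$ of $E_6$. The $E_8$ lattice is obtained from four copies of the $A_2$ lattice by gluing along the tetracode \cite[Chs.~4 and~7]{CS}
\[
\cK=\{(\lambda,\ \mu,\ \lambda+\mu,\ \lambda-\mu)\mid\lambda,\mu\in\FF_3\}\subset\FF_3^4 .
\]
So, with a suitable identification of the factors, $\bS=\mathbf{SL}_3^4/\cK$. The code $\cK$ is its own orthogonal complement. Therefore the centre $Z=\mu_3^4/\cK$ of $\bS$ is identified with $\mu_3^2$ by the coordinates
\[
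c_1=x_1+x_3+x_4,\qquad c_2=x_2+x_3-x_4 .
\]

\begin{theorem}\label{thm:surj}
If $F$ is $3$-closed, the map $H^1(F,\bS)\to H^1(F,E_8)$ is surjective.
\end{theorem}

\begin{proof}
Every class in $H^1(F,E_8)$ comes from the normaliser of $T$, because the twisted group has a maximal torus. The resulting homomorphism from the Galois group to $W$ has a $3$-group as its image. The Weyl group of $\bM$ has index $2240$ in $W$, so it contains a Sylow $3$-subgroup. Hence the class is represented by a cocycle $\xi$ with values in $\bM$.

Let $J$ be the split Albert algebra. The adjoint representation of $E_8$ has an $\bM$-submodule $J\otimes k^3$. Over an algebraic closure, we compute the stabiliser in $E_6$ of a general vector $(z_1,z_2,z_3)$ of this module; see \cite{SV} and \cite[Chs.~VIII--IX]{KMRT} for the standard facts used. The element $z_1$ can be moved to a nonzero scalar, whose stabiliser is $F_4$. Then $z_2$ can be moved to a diagonal matrix with distinct entries, whose stabiliser in $F_4$ is $\mathbf{Spin}_8$. The three off-diagonal entries of $z_3$ are general vectors in the three $8$-dimensional representations of $\mathbf{Spin}_8$. They cut the stabiliser down successively to $\mathbf{Spin}_7$, $G_2$ and $\mathbf{SL}_3$. This $\mathbf{SL}_3$ belongs to a root subsystem $A_2\subset D_4\subset E_6$. So it is conjugate in $E_6$ to a factor of $\bS$, and its connected centraliser in $E_6$ has type $2A_2$.

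The twist of $J\otimes k^3$ by $\xi$ is a vector space over the infinite field $F$, so it contains a general vector. Let $R$ be the stabiliser of that vector in the $E_6$ factor of ${}_\xi\bM$, with its reduced structure. Let $\bS'$ be generated by $R$, by the connected centraliser of $R$ in the $E_6$ factor, and by the $A_2$ factor of ${}_\xi\bM$. Since $F$ is perfect, $\bS'$ is defined over $F$, and it is conjugate to $\bS$ over the algebraic closure. After replacing $\xi$ by an equivalent cocycle, we may assume that $\xi$ normalises $\bS$ and that $\bS'={}_\xi\bS$.

The Galois group acts on the Dynkin diagram of $\bS'$ through a $3$-group. It preserves two of the four components, namely those of $R$ and of the $A_2$ factor of ${}_\xi\bM$. Hence it acts trivially. So the values of $\xi$ act on $\bS$ by inner automorphisms. As $\bS$ contains a maximal torus, it contains its own centraliser, and $\xi$ takes values in $\bS$.
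\end{proof}

\subsection{A fibration}\label{sec:fibration}
Consider the central extension $1\to Z\to\bS\to\mathbf{PGL}_3^4\to1$. An element of $H^1(F,\mathbf{PGL}_3^4)$ is a list of four symbols. It lifts to $\bS$ if and only if its image in $H^2(F,\mu_3^4/\cK)$ is zero, which means that the list has the form $(A,B,A+B,A-B)$. The fibres of $H^1(F,\bS)\to H^1(F,\mathbf{PGL}_3^4)$ are the orbits of $H^1(F,Z)$ \cite[I.\S5.7]{Ser}. We thus have a surjection
\[
H^1(F,\bS)\to\cU(F)
\]
whose fibres are the orbits of $(F^\times/F^{\times3})^2$. This is a fibration in the sense of \cite{BF} and \cite{Rig}. We denote the action by $\xi\mapsto(c_1,c_2)\cdot\xi$. The roots of unity play no role here or in Theorem~\ref{thm:surj}, so this proves Theorem~\ref{thm:C}.

\subsection{Symmetries}\label{sec:symmetries}
The signed permutations
\[
(x_1,x_2,x_3,x_4)\mapsto(-x_1,x_2,-x_4,-x_3),\qquad
(x_1,x_2,x_3,x_4)\mapsto(x_2,x_1,x_3,-x_4)
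\]
preserve $\cK$. Each defines an automorphism of the Dynkin diagram $4A_2$, with a sign standing for the flip of a component. This automorphism preserves the $E_8$ lattice, so it belongs to $W$, and it lifts to an element of $E_8(k)$ normalising $T$ and $\bS$. Conjugation by that element permutes $H^1(F,\bS)$ without changing images in $H^1(F,E_8)$.

A flip replaces an algebra by its opposite and inverts the centre of $\mathbf{SL}_3$. So the two elements, and the conjugate of the first by the second, act on $\cU(F)$ and on $H^1(F,Z)$ as follows:
\begin{align*}
\rho_1&\colon\ (A,B)\mapsto(-A,B), & (c_1,c_2)&\mapsto(c_1^{-1},c_2),\\
\tau&\colon\ (A,B)\mapsto(B,A), & (c_1,c_2)&\mapsto(c_2,c_1),\\
\rho_2&\colon\ (A,B)\mapsto(A,-B), & (c_1,c_2)&\mapsto(c_1,c_2^{-1}).
\end{align*}

\part{Classifying the invariants}

We first determine $\Inv(\cU)$. By Lemma~\ref{lem:normal}, a tight pair over a $3$-closed field is described by a class $C$, two slots $u_1$ and $u_2$ of $C$, and a scalar $t$. We show that an invariant vanishing on linked pairs depends on the two slots only through their product. Once the individual slots have been forgotten, there is enough room to deform $C$ to zero. The fibration of \ref{sec:fibration} then leads from $\Inv(\cU)$ to $\Inv(E_8)$.

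\section{Invariants of tight pairs}

Up to and including Proposition~\ref{prop:vanish}, we fix an invariant $\alpha\in\Inv(\cU)$ that vanishes on all linked pairs.

\subsection{An auxiliary functor}
Let $\cN(F)$ be the set of triples $(C,w,t)$, with $C\in H^2(F,\ZZ/3\ZZ)$ and $w,t\in F^\times/F^{\times3}$, such that
\[
C\text{ and }C+(w,t)\text{ are symbols},\qquad (w)\cdot C=0 .
\]
A \emph{factorisation} of such a triple is a pair of slots $u_1,u_2$ of $C$ with $u_1u_2=w$ modulo cubes. It determines a tight pair $\Pi(C,u_1,u_2,t)$ by \eqref{eq:Pi}. Conversely, if $\Pi(C,u_1,u_2,t)$ is tight, then $(C,u_1u_2,t)\in\cN(F)$, because $(u_1)\cdot C=(u_2)\cdot C=0$.

\begin{lemma}\label{lem:factor}
Let $(C,w,t)\in\cN(F)$.
\begin{enumerate}[\rm (i)]
\item The triple has a factorisation over a finite extension of $F$ of degree prime to $3$.
\item The class $\alpha(\Pi(C,u_1,u_2,t))$ is the same for all factorisations $u_1,u_2$ over $F$.
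\end{enumerate}
\end{lemma}

\begin{proof}
For both statements we may assume that $F$ is $3$-closed. If $C=0$, then $w,1$ is a factorisation, and every factorisation gives a pair with the common slot $t$. So assume that $C$ is the class of a division algebra $D$ of degree $3$.

For $z\in D^\times$, let $Y_z\subset\PP(D)=\PP^8$ be the set of $X$ such that $X$ and $Xz$ are Kummer elements. It is defined by two linear and two quadratic equations. If $\Nrd(z)=w$ modulo cubes, each $X\in Y_z(F)$ gives the factorisation
\begin{equation}\label{eq:fact}
u_1=\Nrd(X)^{-1},\qquad u_2=w\Nrd(X).
\end{equation}
Such a $z$ exists by \eqref{eq:MS}, and $Y_z(F)$ is nonempty by (Q). This proves (i).

Write $f(X)$ for the value of $\alpha$ on the pair given by \eqref{eq:fact}; it does not involve $z$. We claim that $f$ is constant on $Y_z(F)$.

First suppose that $X_0\neq X_1$ are $F$-points of a line contained in $Y_z$, and put $X(y)=(1-y)X_0+yX_1$. This gives a tight pair over $F(y)$. Let $P$ be a closed point of the affine line. If $\Nrd X(P)\neq0$, then $u_1$ and $u_2$ are units at $P$. Over the completion at $P$ the pair is then defined over $F(P)$, so the value of $\alpha$ has no residue. If $\Nrd X(P)=0$, then $D$ is split by $F(P)$, since $X(P)\ne0$. Over the completion the pair then has the common slot $t$, so $\alpha$ vanishes on it. Lemma~\ref{lem:deform} gives $f(X_0)=f(X_1)$.

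Now let $X_0,X_1\in Y_z(F)$ be arbitrary. We look for a point $X_2\in Y_z$ that is orthogonal to both $X_0$ and $X_1$ with respect to both quadratic equations of $Y_z$. These are $4+4=8$ conditions, so $X_2$ exists by (Q). The span of $X_2$ and either $X_i$ lies in $Y_z$. Therefore $f(X_0)=f(X_2)=f(X_1)$, which proves the claim.

Every factorisation has the form \eqref{eq:fact}: choose Kummer elements $X$ and $X'$ with cubes $u_1^{-1}$ and $u_2$, and put $z=X^{-1}X'$. Suppose that two factorisations come from points of $Y_z$ and $Y_{z'}$. The intersection $Y_z\cap Y_{z'}$ is defined by six equations, so it has an $F$-point by (Q). Now (ii) follows from the claim.
\end{proof}

\begin{lemma}\label{lem:beta}
There is an invariant $\beta\in\Inv(\cN)$ such that
\[
\beta(C,w,t)=\alpha(\Pi(C,u_1,u_2,t))
\]
for every factorisation $u_1,u_2$. If $w$ is a slot of $C$, then $\beta(C,w,t)=0$.
\end{lemma}

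\begin{proof}
Given a triple over $F$, choose an extension $F'/F$ of degree $n$ prime to $3$ over which it has a factorisation. Let $\Pi$ be the resulting pair, and put $h=n^{-1}\cor_{F'/F}\alpha(\Pi)$.

Let $L/F$ be any extension over which the triple has a factorisation, with pair $\Pi'$. Let $L_i$ be the residue fields of $L\otimes_FF'$, and $m_i$ the lengths of the corresponding local rings. By Lemma~\ref{lem:factor}(ii), $\alpha(\Pi)$ and $\alpha(\Pi')$ agree over each $L_i$. So
\[
h_L=n^{-1}\sum_im_i\cor_{L_i/L}\big(\alpha(\Pi')_{L_i}\big)=\alpha(\Pi').
\]
By Lemma~\ref{lem:factor}(i), this property characterises $h$ and shows that $h$ is compatible with field extensions. We define $\beta(C,w,t)=h$.

If $w$ is a slot of $C$, then $w^2,w^2$ is a factorisation. Its pair has $A=0$, so it is linked.
\end{proof}

\begin{lemma}\label{lem:noresidue}
Let $\kappa$ be perfect. Every value of $\alpha$ or $\beta$ over $\kappa((\pi))$ has residue $0$.
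\end{lemma}

\begin{proof}
Let $(A,B)$ be a tight pair over $\kappa((\pi))$, with $\partial A=(a)$ and $\partial B=(b)$. We apply \ref{sec:residues} to the four symbols $A$, $B$ and $B\pm A$. There are three cases, according to the order of the subgroup of $\kappa^\times/\kappa^{\times3}$ generated by $a$ and $b$.

If the order is $1$, the pair is defined over $\kappa$, and so is its image under $\alpha$.

If the order is $3$, then three of the four symbols have nonzero residue, and a generator of the subgroup is a slot of all three. They generate the same group as $A$ and $B$. So the pair is linked, and $\alpha(A,B)=0$.

If the order is $9$, then $a$, $b$, $ba$ and $b/a$ are slots of $A$, $B$, $B+A$ and $B-A$ respectively. Lemma~\ref{lem:normal} with $u_1=ba$ and $u_2=b/a$ gives $(A,B)=\Pi(C,u_1,u_2,t)$. Here $w=u_1u_2=b^2$ is a slot of $B$, and hence of $C=B-(w,t)$. So $\alpha(A,B)=\beta(C,w,t)=0$ by Lemma~\ref{lem:beta}.

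A value of $\beta$ becomes a value of $\alpha$ over a finite extension of degree prime to $3$. That extension is again a Laurent series field over a perfect field, and passing to it does not kill a nonzero residue. So the statement for $\beta$ follows.
\end{proof}

\begin{proposition}\label{prop:vanish}
The invariants $\beta$ and $\alpha$ are zero.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:normal}, every value of $\alpha$ over a $3$-closed field is a value of $\beta$. So it suffices to show that $\beta(C,w,t)=0$ for $(C,w,t)\in\cN(F)$ with $F$ $3$-closed. By Lemma~\ref{lem:beta} we may assume that $C\neq0$. Put $B=C+(w,t)$, and take $s$, $u$ and $\epsilon$ from Proposition~\ref{prop:move}.

We make two deformations. In each of them, the hypothesis on residues in Lemma~\ref{lem:deform} holds by Lemma~\ref{lem:noresidue}. The other hypothesis holds because the polynomials involved do not vanish at $y=0$ or $y=1$.

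\emph{Step 1.} Let $n=(1-y)^3+y^3sw\in F[y]$. This is a norm from the algebra obtained by adjoining a cube root of $sw$, so $(sw,n)=0$. Consider
\[
\nu=\big(C+(w,n),\ w,\ t/n\big).
\]
The class $C+(w,n)=C-(s,n)$ has the slot $s$, and it is annihilated by $(w)$. Adding $(w,t/n)$ to it gives the symbol $B$. So $\nu\in\cN(F(y))$. We have $n(0)=1$ and $n(1)=sw$. Therefore
\[
\beta(C,w,t)=\beta(C_1,w,t_1),\qquad\text{where } C_1=C+(w,s),\quad t_1=t/(sw).
\]
Note that $C_1+(w,t_1)=B$.

\emph{Step 2.} Since $u$ is a slot of $C_1$, we can write $C_1=(u,x)$. Then $(w)\cdot(u)\cdot(x)=0$. By \eqref{eq:MS}, $x=\Nrd(z)$ for some element $z$ of the algebra of degree $3$ with class $(w,u)$. Let $m=\Nrd(1-y+yz)\in F[y]$, so that $(w)\cdot(u)\cdot(m)=0$. Consider
\[
\nu'=\big((u,x/m),\ w,\ t_1m^{-\epsilon}\big).
\]
The first entry is a symbol annihilated by $(w)$. Moreover
\[
(u,x/m)+(w,t_1m^{-\epsilon})=B-(uw^\epsilon,m)
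\]
is a symbol, because $uw^\epsilon$ is a slot of $B$. So $\nu'\in\cN(F(y))$. We have $m(0)=1$ and $m(1)=x$. Therefore
\[
\beta(C_1,w,t_1)=\beta(0,w,t_1x^{-\epsilon}),
\]
and this is zero by Lemma~\ref{lem:beta}.
\end{proof}

\begin{theorem}\label{thm:pairs}
An invariant of $\cU$ that vanishes on linked pairs is zero. The $H(k)$-module $\Inv(\cU)$ is free with basis $\{1,A,B\}$.
\end{theorem}

\begin{proof}
The first statement is Proposition~\ref{prop:vanish}. Let $\alpha\in\Inv(\cU)$, and subtract a constant so that $\alpha(0,0)=0$. The map
\[
(e,s_1,s_2)\mapsto\alpha\big((e,s_1),(e,s_2)\big)
\]
is an invariant of $\mu_3^3$, so it has an expansion \eqref{eq:expand}. It vanishes if $e=1$, and also if $s_1=s_2=1$. So the only monomials that can occur are $(e)(s_1)$, $(e)(s_2)$ and $(e)(s_1)(s_2)$. Inverting all three variables leaves the pair unchanged but changes the sign of the last monomial, so its coefficient is zero. Thus $\alpha$ agrees on linked pairs with $A\lambda_1+B\lambda_2$ for some $\lambda_1,\lambda_2\in H(k)$. By the first statement, they agree on all tight pairs. Linear independence follows from the uniqueness in \eqref{eq:expand}.
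\end{proof}

\section{Invariants of $E_8$}

\subsection{Residues along the fibration}\label{sec:fib-residues}
Let $a$ be an invariant of $E_8$. We use the same letter for its restriction to $\bS$. For $\xi\in H^1(L,\bS)$, the map $(c_1,c_2)\mapsto a((c_1,c_2)\cdot\xi)$ is an invariant of $\mu_3^2$ over $L$. By \eqref{eq:expand} there are unique invariants $a_1,a_2,a_{12}$ of $\bS$ such that
\begin{equation}\label{eq:twist}
a((c_1,c_2)\cdot\xi)=a(\xi)+(c_1)\,a_1(\xi)+(c_2)\,a_2(\xi)+(c_1)(c_2)\,a_{12}(\xi).
\end{equation}
These are the residues of \cite{Rig}, for a fibre of rank two. Twist twice and compare coefficients. This shows that $a_{12}$ is constant on the orbits of $H^1(L,Z)$, and that if $a_{12}=0$ then so are $a_1$ and $a_2$. By \ref{sec:fibration}, an invariant of $\bS$ that is constant on these orbits is an invariant of $\cU$.

\begin{theorem}\label{thm:E8}
The $H(k)$-module $\Inv(E_8)$ is free with basis $\{1,r\}$. If $\xi\in H^1(L,\bS)$ lies over the pair $(A,B)$, then
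\begin{equation}\label{eq:rost}
r((c_1,c_2)\cdot\xi)-r(\xi)=\pm\big((c_1)\cdot A+(c_2)\cdot B\big),
\end{equation}
with a sign that is independent of $\xi$.
\end{theorem}

\begin{proof}
Let $a\in\Inv(E_8)$. Its restriction to $\bS$ is unchanged by the symmetries of \ref{sec:symmetries}. Applying $\rho_1$ and $\rho_2$ to \eqref{eq:twist} shows that $a_{12}$ changes sign when $A$ is replaced by $-A$, and also when $B$ is replaced by $-B$. By Theorem~\ref{thm:pairs}, $a_{12}$ is a linear combination of $1$, $A$ and $B$. So $a_{12}=0$.

Therefore $a_1,a_2\in\Inv(\cU)$. The same symmetries show that $a_1$ is odd in $A$ and even in $B$. So $a_1=A\lambda$ for some $\lambda\in H(k)$, and then $\tau$ gives $a_2=B\lambda$. Thus we have an element $\lambda=\lambda(a)\in H(k)$ such that
\[
a((c_1,c_2)\cdot\xi)-a(\xi)=\big((c_1)\cdot A+(c_2)\cdot B\big)\cdot\lambda(a).
\]
It is unique by \eqref{eq:expand}, applied to linked pairs. So $a\mapsto\lambda(a)$ is a homomorphism of right $H(k)$-modules, of degree $-3$.

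Suppose that $\lambda(a)=0$. Then the restriction of $a$ to $\bS$ is an invariant of $\cU$. It is even in $A$ and in $B$, so it is constant by Theorem~\ref{thm:pairs}. By Theorem~\ref{thm:surj} and \ref{sec:closed}, $a$ itself is constant. We have shown that $\lambda$ embeds the module of normalised invariants in $H(k)$.

The Rost invariant of $E_8$ has order $60$ \cite[Part~2, \S16]{GMS}, so $r\neq0$. Hence $\lambda(r)$ is a nonzero element of $H^0(k,\ZZ/3\ZZ)$, that is, $\lambda(r)=\pm1$. This gives \eqref{eq:rost}. It also shows that $\lambda$ is an isomorphism on normalised invariants, and that they are freely generated by $r$.
\end{proof}

\subsection{Arbitrary base fields}\label{sec:general-k}
We now prove Theorem~\ref{thm:A}. Let $k$ be any field of characteristic not $2$ or $3$. Purely inseparable extensions do not change Galois cohomology with finite coefficients, so we may assume that $k$ is perfect. Let $k'=k(\omega)$ and $n=[k':k]\leq2$. Let $a$ be a normalised invariant with values in $H^d(*,\mu_3^{\otimes j})$. By Theorem~\ref{thm:E8}, its restriction to extensions of $k'$ is $\lambda'\cdot r$ for some class $\lambda'$ over $k'$. For any $L/k$ and $\xi\in H^1(L,E_8)$, the projection formula gives
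\[
n\,a(\xi)=\cor_{L\otimes k'/L}\big(\lambda'\cdot r(\xi)\big)=\cor_{k'/k}(\lambda')\cdot r(\xi).
\]
So $a=\lambda\cdot r$ with $\lambda=n^{-1}\cor_{k'/k}(\lambda')$. The class $\lambda$ is unique, because restriction to $k'$ is injective. \qed

\subsection{Invariants of odd order}\label{sec:odd}
From now on $k$ has characteristic $0$. We prove Theorem~\ref{thm:B}(1), using three published results.
\begin{enumerate}[(a)]
\item The greatest common divisor of the degrees of the splitting fields of an $E_8$-torsor divides $2^6\cdot3^2\cdot5$ \cite{Tot}. So this number kills every normalised invariant.
\item By the norm residue theorem \cite{Voe}, the $p$-torsion of $H^d(L,\QQ/\ZZ(d-1))$ is $H^d(L,\mu_p^{\otimes(d-1)})$, and $H^d(L,\mu_p^{\otimes d})=K^M_d(L)/p$.
\item The normalised invariants of $E_8$ of order dividing $5$ form a free $K^M_*(k)/5$-module, generated by the $5$-primary part of the Rost invariant. On a suitable subgroup $\ZZ/5\ZZ\times\mu_5\times\mu_5$, this generator restricts to a nonzero multiple of the cup product of the three coordinates \cite[\S\S14--15]{Gar09}.
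\end{enumerate}

By (a) and (c), it remains to treat a normalised invariant $a$ with $9a=0$. By (b) and Theorem~\ref{thm:A}, we have $3a=\lambda\cdot r$ for some $\lambda\in K^M_{d-3}(k)/3$.

Let $L=k(\omega)(e,s)((c))$, and let $\xi\in H^1(L,\bS)$ lie over the pair $((e,s),0)$. Over $L(\sqrt[3]{e})$, both $\xi$ and $(c,1)\cdot\xi$ come from $Z\subset T$, so they become trivial as $E_8$-torsors. Hence $3a$ vanishes on both. By \eqref{eq:rost},
\begin{equation}\label{eq:test}
\lambda\cdot r((c,1)\cdot\xi)-\lambda\cdot r(\xi)=\pm\lambda\cdot(c)\cdot(e)\cdot(s).
\end{equation}
The right-hand side has nonzero residue unless $\lambda=0$. So $3a=0$, and Theorem~\ref{thm:A} applies to $a$ itself. \qed

\subsection{Unramified cohomology}\label{sec:unramified}
We prove Theorem~\ref{thm:B}(2). Unramified cohomology is a stable birational invariant, so we may choose the representation $V$. Choose it with an open subset $U$, whose complement has codimension at least $2$, such that $U\to X=U/E_8$ is a torsor.

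Let $\theta$ be an unramified class of odd order. It is the value on the generic torsor of an invariant $a$, whose value on the fibre over a point $x\in X(L)$ is the specialisation of $\theta$ at $x$ \cite[Part~1, Appendix~C]{GMS}. Let $\overline X$ be a smooth compactification of $X$. The class $\theta$ extends to the local ring of every point of $\overline X$ \cite[\S4.1]{CT}. Every point of $X$ over a Laurent series field extends to a point of $\overline X$ over the power series ring. Therefore all values of $a$ over Laurent series fields have residue $0$.

By part (1), $a$ is the sum of a constant and the product of some $\lambda\in K^M_{d-3}(k)/15$ with the odd part of the Rost invariant. Equation \eqref{eq:test} shows that $\lambda$ is zero modulo $3$. The cup product in \ref{sec:odd}(c) shows in the same way that $\lambda$ is zero modulo $5$. So $a$ is constant, and $\theta$ comes from $k$. \qed

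\subsection{Summary}
Table~\ref{table:summary} lists the degrees in a basis of the mod $p$ invariants, for each split simply connected exceptional group and each odd torsion prime $p$, together with the result for tight pairs. For simplicity we take $k$ of characteristic $0$ and containing the $p$-th roots of unity.

\begin{table}[hbt]
\begin{center}
\begin{tabular}{l|cll}
Functor & $p$ & Degrees & Reference\\ \hline
$F_4$-torsors & $3$ & $0,3$ & \cite{GMS,Gar09}\\
$E_6$-torsors & $3$ & $0,3,4$ & \cite{Gar09}\\
$E_7$-torsors & $3$ & $0,3$ & \cite{Gar09}\\
$E_8$-torsors & $5$ & $0,3$ & \cite{Gar09}\\
$E_8$-torsors & $3$ & $0,3$ & Theorem~\ref{thm:E8}\\
Tight pairs & $3$ & $0,2,2$ & Theorem~\ref{thm:pairs}
\end{tabular}
\medskip
\caption{Invariants at odd primes.}\label{table:summary}
\end{center}
\end{table}

\end{document}
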